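# Failure of the Hopf property in a relatively hyperbolic group is always peripheral

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finitely generated relatively hyperbolic group, with arbitrary peripheral subgroups. We prove that if a surjective endomorphism of $G$ is not injective, then some power of it, composed with an inner automorphism, restricts to a surjective non-injective endomorphism of a finitely generated parabolic subgroup. Hence $G$ is Hopfian if all finitely generated subgroups of its peripheral subgroups are Hopfian, and also if its peripheral subgroups satisfy the ascending chain condition on normal subgroups.

## 1. Introduction

A group is *Hopfian* if every surjective endomorphism of it is injective.

### Previous results

Sela [Se] proved that torsion-free hyperbolic groups are Hopfian. Groves [G1] adapted the proof to torsion-free groups acting geometrically on CAT(0) spaces with isolated flats and abelian flat stabilisers. These groups are hyperbolic relative to abelian subgroups [HK]. The Hopf property was later proved for all torsion-free groups hyperbolic relative to abelian subgroups [G2], and for all hyperbolic groups [WR].

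The strongest general result I know is due to Groves and Hull [GH, Theorem D]: a group hyperbolic relative to equationally Noetherian subgroups is equationally Noetherian, and hence Hopfian if it is finitely generated. There are also results for free products [DN], for groups with no nontrivial action on an $\mathbb R$-tree [BS], and for peripheral subgroups that are $\mathbb Z$-central extensions of hyperbolic groups [MS].

Osin [O1, Problem 5.5] asked whether it is enough that the peripheral subgroups be Hopfian. Kim and Lee [KL] showed that it is not; see also [KAL].

### New results

Write $\operatorname{ad}_g(x)=gxg^{-1}$. In the following statements, $G$ is finitely generated and hyperbolic relative to a finite collection $\mathcal P$ of subgroups. Torsion is allowed, and endomorphisms need not respect $\mathcal P$.

**Theorem A.** *Let $\varphi:G\to G$ be a surjective endomorphism that is not injective. Then there are $k\ge1$, $g\in G$, $P\in\mathcal P$ and a finitely generated subgroup $Q\le P$ such that $\psi=\operatorname{ad}_g\circ\varphi^k$ satisfies $\psi(Q)=Q$ and $\psi|_Q$ is not injective.*

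**Corollary B.** *A surjective endomorphism $\varphi$ of $G$ is injective if and only if, for each $P\in\mathcal P$, the chain $(P\cap\ker\varphi^n)_n$ stabilises.*

**Corollary C.** *The group $G$ is Hopfian if each $P\in\mathcal P$ satisfies at least one of the following conditions:*

1. *every finitely generated subgroup of $P$ is Hopfian;*
2. *$P$ satisfies the ascending chain condition on normal subgroups.*

Both corollaries follow at once. In Theorem A the group $Q$ is not Hopfian, and the subgroups $Q\cap\ker\psi^m=Q\cap\ker\varphi^{km}$ increase strictly with $m$.

Equationally Noetherian groups satisfy condition 1. So Corollary C contains the Hopf theorems of [Se, G1, G2, WR, GH] for $G$, and its proof does not use them.

It is strictly more general. Condition 1 holds for all residually finite groups, and condition 2 holds for all simple groups. Grigorchuk's group and Thompson's simple groups contain infinite direct sums of non-abelian groups. They therefore have infinite descending chains of centralisers, so no group containing one of them is equationally Noetherian. The residually finite case could also be obtained by combining Dehn filling [O4] with [WR], but that route needs the peripheral subgroups to have many quotients.

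By [KL], one cannot always take $Q=P$, and condition 1 cannot be weakened to "$P$ is Hopfian". Our results concern $G$ itself; we make no claim about its other finitely generated subgroups.

### Method

As in [Se], we pass to $L=G/\bigcup_n\ker\varphi^n$, on which $\varphi$ induces an automorphism, and we use a JSJ splitting preserved by that automorphism. We do not use the shortening argument, and we do not need finitely generated edge groups. Instead we prove that the automorphism is locally periodic on rigid vertex groups (§5). This lets us lift all vertex groups to $G$ equivariantly. Equivariant lifts are unique, so they agree on edge groups and can be glued (§6).

## 2. Background

Finite groups count as virtually cyclic. Ultrafilters are non-principal ultrafilters on $\mathbb N$, and "a.e." refers to the ultrafilter under discussion.

### 2.1. Relatively hyperbolic groups

We discard the finite members of $\mathcal P$. A subgroup of $G$ is *parabolic* if it is conjugate into a member of $\mathcal P$. It is *elementary* if it is parabolic or virtually cyclic. We use the following standard facts.

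**(R1)** [GL2, §3] There is a constant $C\geq 1$, fixed from now on, such that every elementary subgroup $B$ of order $>C$ lies in a unique maximal elementary subgroup $E(B)$. This subgroup is self-normalising. Finite subgroups of order $>C$ are parabolic. Distinct peripheral cosets $gP$ give distinct maximal elementary subgroups $gPg^{-1}$. Every non-elementary subgroup contains a non-abelian free group.

Consequently the centraliser $Z$ of a non-elementary subgroup $B$ has order $\le C$. Indeed, $Z\le E(\langle b\rangle)$ for any $b\in B$ of infinite order, and $|Z|>C$ would then give $B\le E(Z)$.

**(R2)** [O2, Corollary 1.7] If $a$ has infinite order and is not parabolic, then $G$ is hyperbolic relative to $\mathcal P\cup\{E(\langle a\rangle)\}$. This enlargement does not change the class of elementary subgroups, so (R1) still holds with the same $C$.

**(R3)** [O1], [O3, Proposition 5.2] Let $X$ be the Cayley graph of $G$ with respect to the disjoint union of a finite generating set and the sets $P\setminus\{1\}$. Then $X$ is hyperbolic and $G$ acts acylindrically on it. Non-parabolic elements of infinite order are loxodromic.

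**(R4)** [O1, Lemma 2.27] Suppose a cycle of length $\le\ell$ in $X$ has an edge from $g$ to $gp$ labelled by $p\in P$, and no other edge labelled by a letter of $P$ with endpoints in $gP$. Then $p$ lies in a finite set depending only on $\ell$.

Say that an action on a $\delta$-hyperbolic graph, with $\delta\ge1$, *has constants* $(\delta,R,N)$ if, for any two points at distance $\ge R$, at most $N$ elements move both by at most $1000\delta$. Acylindrical actions have such constants, and they satisfy the following estimate.

**(E)** If more than $N$ elements move $p$ by at most $1$ and $q$ by at most $b$, then $d(p,q)\le b+R+10\delta$.

Indeed, by thinness of quadrilaterals, these elements move each point of $[p,q]$ at distance $\ge b+10\delta$ from $q$ by at most $10\delta$.

### 2.2. Trees

Trees are simplicial unless called $\mathbb R$-trees, and actions on simplicial trees have no inversions. A subgroup is *elliptic* if it fixes a point. It is *small* in a tree if it fixes a vertex or an end, or preserves a line. A subgroup is small if it contains no non-abelian free group, or if all its elements are elliptic.

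An action is *$(2,C)$-acylindrical* if segments of length $3$ have pointwise stabilisers of order $\le C$. Such actions have constants $(\delta,R,N)$ depending only on $C$. They also have the following property.

**(T)** A small subgroup is elliptic or virtually cyclic. A subgroup all of whose elements are elliptic is elliptic.

To see this, note that a small non-elliptic subgroup has a subgroup of index $\le2$ fixing an end. The kernel of the resulting translation homomorphism to $\mathbb Z$ has order $\le C$, because each of its finite subsets fixes a ray. The second assertion now follows from Serre's lemma.

Let $U$ be finitely generated. Let $\mathcal A$ be a family of subgroups closed under conjugation and taking subgroups, and let $\mathcal H$ be any family of subgroups. An *$(\mathcal A,\mathcal H)$-tree* is a minimal $U$-tree with edge stabilisers in $\mathcal A$ in which all members of $\mathcal H$ are elliptic. A *JSJ tree* is one whose edge stabilisers are elliptic in all $(\mathcal A,\mathcal H)$-trees, and which maps equivariantly to every other one with that property. All JSJ trees have the same elliptic subgroups.

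**Theorem 2.1** (Guirardel–Levitt [GL3, §8.2]). *Suppose $\mathcal A$ contains all virtually cyclic subgroups, and its members are small in all $(\mathcal A,\mathcal H)$-trees. Suppose that for each $(\mathcal A,\mathcal H)$-tree $T$ there is a $(2,C)$-acylindrical $(\mathcal A,\mathcal H)$-tree $T^*$ such that:*

- *subgroups elliptic in $T$ are elliptic in $T^*$;*
- *edge stabilisers of $T^*$ are elliptic in $T$;*
- *each vertex stabiliser of $T^*$ is elliptic in $T$ or belongs to $\mathcal A$.*

*Then a JSJ tree exists. Each of its vertex stabilisers is elliptic in all $(\mathcal A,\mathcal H)$-trees, or small in all of them, or quadratically hanging (QH) with finite fibre.*

We use two consequences of the definition of a QH group with finite fibre [GL3, §5]. It is a hyperbolic group, and its intersection with any member of $\mathcal H$ is virtually cyclic.

An arc of an $\mathbb R$-tree is *stable* if all its subarcs have the same pointwise stabiliser. The next result is a special case of the relative version of Guirardel's structure theorem.

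**Theorem 2.2** (Guirardel [Gu, Theorem 5.1]). *Let $V$ be generated by a finite set and subgroups $D_1,\dots,D_m$. Let $V$ act minimally and nontrivially on an $\mathbb R$-tree $Y$, with each $D_i$ elliptic. Suppose that stabilisers of unstable arcs have bounded finite order. Then either $V$ splits relative to the $D_i$ over the stabiliser of an unstable arc or of an infinite tripod, or $Y$ is a graph of actions whose vertex actions are simplicial, axial, or of Seifert type.*

An axial action is an action on a line. A Seifert type action is, modulo its kernel, dual to an arational measured foliation on a compact $2$-orbifold.

Finally, in a finite graph of groups with finitely generated fundamental group, each vertex group is generated by a finite set and its incident edge groups [Gu, §1].

## 3. The limit group

Fix a surjective endomorphism $\varphi$ of $G$. Put
$$K=\bigcup_n\ker\varphi^n,\qquad L=G/K,$$
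and let $\eta:G\to L$ be the quotient map. Since $\varphi^{-1}(K)=K$, there is an automorphism $\nu$ of $L$ with $\nu\eta=\eta\varphi$.

For each $x\in L$ choose a preimage $x_0\in G$, and put $x_n=\varphi^n(x_0)$. Then $\eta(x_n)=\nu^n(x)$, so distinct elements $x,y$ have $x_n\ne y_n$ for all $n$. For given $x,y$ and all large $n$, we have $(xy)_n=x_ny_n$ and $(\nu x)_n=x_{n+1}$.

For a finite set $S\subset L$, write $S_n=\{x_n:x\in S\}$. The group $\langle S_n\rangle$ surjects onto $\langle S\rangle$. If $\langle S\rangle$ is finitely presented, this surjection is an isomorphism for large $n$.

Let $\Lambda=L\rtimes\langle t\rangle$, where $t$ has infinite order and $txt^{-1}=\nu(x)$. For $\beta\in\Lambda$ write $\beta(x)=\beta x\beta^{-1}$. Call $\beta=gt^k$, with $g\in L$, *positive* if $k\ge1$.

**Definition.** A finite subset of $L$ is *periodic* if a positive element of $\Lambda$ centralises it. A subgroup is *locally periodic* if all its finite subsets are periodic.

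For a nonempty set $J$ of ultrafilters, let $\mathcal E_J$ be the family of subgroups $A\le L$ such that $\langle S_n\rangle$ is elementary $\omega$-a.e., for every finite $S\subset A$ and every $\omega\in J$. Let $\mathcal H_J$ consist of the finitely generated members of $\mathcal E_J$ that are not virtually cyclic. If $\langle S\rangle\in\mathcal H_J$, then $\langle S_n\rangle$ is parabolic whenever it is elementary.

When $J=\{\omega\}$ we write $\mathcal E_\omega,\mathcal H_\omega$. When $J$ is the set of all ultrafilters we write $\mathcal E,\mathcal H$. Thus $A\in\mathcal E$ means that, for each finite $S\subset A$, the group $\langle S_n\rangle$ is elementary for all large $n$. The families $\mathcal E$ and $\mathcal H$ are $\Lambda$-invariant. The family $\mathcal E_\omega$ is $L$-invariant, but need not be $\Lambda$-invariant.

**Lemma 3.1.**

*(a) Locally virtually abelian subgroups of $L$ belong to $\mathcal E$.*

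*(b) Each $A\in\mathcal E_J$ of order $>C$ lies in a unique maximal member $M_J(A)$ of $\mathcal E_J$, which is self-normalising in $L$.*

*(c) If $A\notin\mathcal E$, then its centraliser in $L$ has order $\le C$.*

*Proof.* (a) If $\langle S\rangle$ is virtually abelian, it is finitely presented. So $\langle S_n\rangle$ is virtually abelian, hence elementary, for large $n$.

(b) Choose $S\subset A$ with $|S|=C+1$, and put
$$M=\{x\in L:\ x_n\in E(\langle S_n\rangle)\ \ \omega\text{-a.e., for all }\omega\in J\}.$$
This subgroup belongs to $\mathcal E_J$ and contains every member of $\mathcal E_J$ that contains $S$. If $g$ normalises $M$, then $gSg^{-1}\subset M$, so $g_n$ normalises $E(\langle S_n\rangle)$ a.e. Hence $g\in M$.

(c) For some finite $S\subset A$, the group $\langle S_n\rangle$ is non-elementary for infinitely many $n$. Apply the centraliser bound following (R1). ∎

## 4. A canonical splitting

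The next lemma is the tree of cylinders construction of [GL1], in the form we need.

**Lemma 4.1.** *Let $B\le L$ act minimally on a tree $T$ that is not a point. Suppose that edge stabilisers belong to $\mathcal E_J$ and have order $>2C$, and that all members of $\mathcal H_J$ contained in $B$ are elliptic. Then there is a minimal $(2,C)$-acylindrical bipartite $B$-tree $T_c$ with the following properties.*

*(a) Vertices of the first kind are the vertices $v$ of $T$ with $B_v\notin\mathcal E_J$. Stabilisers of vertices of the second kind are distinct maximal $\mathcal E_J$-subgroups of $B$. Edge stabilisers have order $>2C$.*

*(b) Subgroups elliptic in $T$ are elliptic in $T_c$.*

*(c) If $B\notin\mathcal E_J$, then $T_c$ is determined by the family of $\mathcal E_J$-subgroups of $B$ and the family of subgroups elliptic in $T$.*

*Proof.* For an edge $e$, put $M_e=B\cap M_J(B_e)$. We first prove:

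$(*)$ If $M$ is a maximal $\mathcal E_J$-subgroup of $B$, and $M\cap B_v$ and $M\cap B_w$ have order $>2C$, then $M_e=M$ for every edge $e$ of $[v,w]$.

Either $M$ is locally virtually cyclic, or each of its elements lies in a member of $\mathcal H_J$ contained in $M$. In both cases $M$ is small in $T$. Whether it fixes a vertex, fixes an end, or preserves a line, each edge $e$ of $[v,w]$ is fixed by a subgroup of index $\le2$ in $M\cap B_v$ or in $M\cap B_w$. So $|M\cap B_e|>C$, and Lemma 3.1(b) gives $(*)$.

By $(*)$, the edges with a given value $M$ of $M_e$ form a subtree, called a *cylinder*. Its stabiliser is $M$, and it contains $v$ if and only if $|M\cap B_v|>2C$. Distinct cylinders share at most one vertex. A vertex $v$ lies in more than one cylinder if and only if $B_v\notin\mathcal E_J$.

Let $T_c$ be the incidence graph of these vertices and the cylinders. It is a minimal tree [GL1], and (a) and (b) follow from the construction. A segment of length $3$ contains two vertices of the second kind, so its stabiliser has order $\le C$.

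For (c), vertices of the first kind correspond to the maximal elliptic subgroups not in $\mathcal E_J$. By $(*)$ and minimality, those of the second kind correspond to the maximal $\mathcal E_J$-subgroups that meet at least two groups of the first kind in more than $2C$ elements. Vertices of different kinds are adjacent exactly when their stabilisers share more than $2C$ elements. ∎

By Linnell's accessibility theorem [Li], $L$ acts on a tree with finite quotient and edge stabilisers of order $\le2C$, such that no vertex stabiliser splits over a subgroup of order $\le2C$. Call this the *Linnell tree*. Its vertex stabilisers are finitely generated.

The infinite vertex stabilisers are the maximal infinite subgroups that are elliptic in every $L$-tree with edge stabilisers of order $\le2C$. So $\Lambda$ permutes them. They are self-normalising in $L$ and form finitely many conjugacy classes.

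Fix one of them, $U$, and let $\Lambda_U$ be its normaliser in $\Lambda$. Then $\Lambda_U\cap L=U$, and $\Lambda_U$ contains a positive element.

**Proposition 4.2.** *The group $\Lambda_U$ acts on a tree $T_U$ with $T_U/U$ finite. Edge stabilisers in $U$ belong to $\mathcal E$ and have order $>2C$. Each vertex has one of three types, according to its stabiliser in $U$.*

- ***Elementary.** The stabiliser is a maximal $\mathcal E$-subgroup of $U$. Distinct elementary vertices have distinct stabilisers.*
- ***Surface.** The stabiliser is finitely presented, and the incident edge stabilisers are finitely generated.*
- ***Rigid.** The stabiliser $V$ is not in $\mathcal E$. Let $D_1,\dots,D_m$ be the stabilisers of representatives of the $V$-orbits of incident edges, and put $\mathcal D=\{D_1,\dots,D_m\}\cup\{H\in\mathcal H:H\le V\}$. Then:*
  - *(V1) $V$ is elliptic in every $V$-tree with edge stabilisers in $\mathcal E$ in which all members of $\mathcal D$ are elliptic;*
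  - *(V2) $V$ does not split relative to the $D_i$ over a subgroup of order $\le2C$.*

*Every edge has exactly one elementary endpoint.*

*Proof.* If $U\in\mathcal E$, take a point. Otherwise, restrict $\mathcal E$ and $\mathcal H$ to subgroups of $U$ for this proof. Edge stabilisers of minimal $U$-trees have order $>2C$. Members of $\mathcal E$ are small in $(\mathcal E,\mathcal H)$-trees, as in the proof of Lemma 4.1. So Theorem 2.1 applies, with $T^*=T_c$ for nontrivial $T$.

Let $T$ be a JSJ tree. Put $T_U=T_c$, or $T_U=T$ if $T$ is a point. The group $\Lambda_U$ preserves $\mathcal E$ and $\mathcal H$, and hence the family of subgroups elliptic in $T$. By Lemma 4.1(c) it acts on $T_U$. Vertices of the second kind are elementary. Any other vertex has a stabiliser $V\notin\mathcal E$ that is a vertex stabiliser of $T$.

Suppose $V$ is elliptic in all $(\mathcal E,\mathcal H)$-trees. A $V$-tree in which the $D_i$ are elliptic can be used to refine $T_U$ at this vertex. For a tree as in (V1), the refinement has edge stabilisers in $\mathcal E$, and all members of $\mathcal H$ are elliptic in it. This proves (V1). A splitting as in (V2) would similarly give a splitting of $U$ over a subgroup of order $\le2C$. So the vertex is rigid.

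Suppose instead that $V$ is not elliptic in some $(\mathcal E,\mathcal H)$-tree $T'$. Since $V\notin\mathcal E$, it is not elliptic in $T'_c$. By (T) it is not small in $T'_c$. Thus $V$ is QH with finite fibre. An $\mathcal E$-subgroup of $V$ contains no member of $\mathcal H$, so it is locally virtually cyclic. As $V$ is hyperbolic, such a subgroup is virtually cyclic. So the vertex is of surface type. ∎

Since $T_U/U$ is finite, every vertex of $T_U$ is fixed by a positive element of $\Lambda_U$.

## 5. Rigid vertex groups are locally periodic

### 5.1. Enlarging the peripheral structure

**Lemma 5.1.** *After adding finitely many virtually cyclic subgroups to $\mathcal P$ by (R2), the following holds. For every finite subset $S$ of an edge stabiliser of the $U$-tree $T_U$, the group $\langle S_n\rangle$ is parabolic for all large $n$.*

*Proof.* It suffices to treat finite subsets of the stabiliser $M$ of one elementary vertex from each $U$-orbit. If $M$ contains a member of $\mathcal H$, or a finite subgroup of order $>C$, the conclusion already holds: enlarge $S$ to contain generators of that subgroup.

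Otherwise $M$ is locally virtually cyclic and contains an element $a$ of infinite order. Let $\beta=gt^k$ be positive and normalise $M$. Then $\beta(a)^r=a^s$ for some nonzero integers $r,s$. For large $n$ this gives
$$g_na_{n+k}^rg_n^{-1}=a_n^s.$$
So the groups $E(\langle a_n\rangle)$ form finitely many conjugacy classes. Add a representative of each non-parabolic class to $\mathcal P$. For finite $S\subset M$ and large $n$, we have $S_n\subset E(\langle a_n\rangle)$, which is now parabolic. ∎

For the rest of §5, $\mathcal P$ and $X$ refer to this enlarged structure. The constant $C$ and the families $\mathcal E_J,\mathcal H_J$ are unchanged.

### 5.2. A forest of cosets

Fix an ultrafilter $\omega$. Let $G^*$ and $P^*$ be the ultrapowers of $G$ and of $P\in\mathcal P$. Embed $G$ in $G^*$ diagonally, and embed $L$ by $x\mapsto(x_n)$.

Let $\mathcal F_\omega$ be the bipartite graph whose vertices are the cosets $cG$, called *plain vertices*, and the cosets $cP^*$, called *cone vertices*, for $c\in G^*$ and $P\in\mathcal P$. Join a plain vertex to a cone vertex when the cosets intersect. (Compare the treatment of non-divergent sequences in [GH, §7].)

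By Lemma 5.1 and (R1), each edge stabiliser of $T_U$ in $U$ fixes a cone vertex. So does each member of $\mathcal H_\omega$.

**Lemma 5.2.**

*(a) $\mathcal F_\omega$ is a forest. The vertices $cG$ and $c'G$ lie in the same component if and only if $d_X(c_n,c'_n)$ is $\omega$-bounded.*

*(b) In $L$, stabilisers of plain vertices are locally periodic, and stabilisers of cone vertices belong to $\mathcal E_\omega$. Two distinct cone vertices have common stabiliser of order $\le C$.*

*(c) A finite subgroup of $L$ of order $>C$ preserves at most one component.*

*(d) An infinite subgroup of $L$ fixing a cone vertex preserves only the component of that vertex.*

*(e) A periodic element of $L$ fixes a vertex in each component that it preserves.*

*Proof.* (a) An embedded cycle gives a relation $p_1g_1\cdots p_rg_r=1$, with $g_j\in G$ and $p_j\in P_j^*\setminus G$, in which the $p_j$ are read in distinct peripheral cosets. Spell each $g_j$ in the finite generating set. For a.e. $n$ we obtain a cycle in $X$, of length independent of $n$, to which (R4) applies. Thus the coordinates of $p_1$ lie a.e. in a finite set. Hence $p_1\in G$, a contradiction.

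Both conditions in the second assertion say that $c^{-1}c'$ lies in the subgroup generated by $G$ and the groups $P^*$.

(b) Let the finite set $S$ fix $cG$. There are elements $\gamma_s\in G$ such that $s_n=c_n\gamma_sc_n^{-1}$ for all $s\in S$ and a.e. $n$. Take two such indices $n<n'$ and apply $\eta$. This gives $h\in L$ with $\nu^{n'}(s)=h\nu^n(s)h^{-1}$ for all $s\in S$. So the positive element $(ht^n)^{-1}t^{n'}$ centralises $S$. The assertions about cone vertices follow from (R1).

(c) Such a subgroup $F$ fixes a vertex in each component it preserves. If it fixes $cG$, then $c^{-1}Fc\le G$ is parabolic by (R1), so $F$ fixes an adjacent cone vertex. By (b), $F$ fixes at most one cone vertex.

(d) Suppose the subgroup fixes $cP^*$ and preserves the component of $oG$. Each of its elements moves $c_n$ by at most $1$, and $o_n$ by a bounded amount, a.e. Apply (E) to $N+1$ elements, and then apply (a).

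(e) We may assume that the periodic element $x$ has infinite order. For some $k\ge1$, the element $x_{n+k}$ is conjugate to $x_n$ for all large $n$. Hence $x=c\gamma c^{-1}$ with $\gamma\in G$ and $c\in G^*$. If $\gamma$ is parabolic, use (d).

Otherwise $\gamma$ is loxodromic, so points of $X$ moved a bounded amount by $\gamma$ lie a bounded distance from $\langle\gamma\rangle$. If $x$ preserves the component of $oG$, there are therefore integers $m_n$ with $d_X(o_n,c_n\gamma^{m_n})$ bounded a.e. The vertex $(c_n\gamma^{m_n})G$ lies in that component and is fixed by $x$. ∎

### 5.3. A compactness lemma

Fix a rigid vertex group $V$, with $D_1,\dots,D_m$ and $\mathcal D$ as in Proposition 4.2. The following lemma will be applied both to $X$ and to a sequence of trees.

**Lemma 5.3.** *Let groups $\Gamma_n$ act on hyperbolic graphs $X_n$, with constants $(\delta,R,N)$ independent of $n$. Suppose $V$ is embedded in the ultraproduct $\prod_n\Gamma_n/\omega$, and write its elements as $x=(x_n)$. For $A\le V$, call a sequence of vertices $p_n\in X_n$* $A$-bounded *if $d(p_n,x_np_n)$ is $\omega$-bounded for each $x\in A$. Assume:*

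1. *for each $A\in\mathcal D$ there are vertices $p_n$ such that each $x\in A$ satisfies $d(p_n,x_np_n)\le1$ a.e.;*
2. *if $F\le V$ is finite of order $>C$, then any two $F$-bounded sequences are at $\omega$-bounded distance.*

*Then there is a $V$-bounded sequence.*

*Proof.* Choose a finite set $S$ that generates $V$ together with the $D_i$. Include in $S$ each finite $D_i$, and $N+1$ elements of each infinite $D_i$. Let $o_n$ be a vertex minimising $\max_{s\in S}d(o_n,s_no_n)$, and let $\lambda_n$ be this minimum.

If $D_i$ is infinite, (E) shows that the vertices $p_n$ given by assumption 1 lie within $\lambda_n+R+10\delta$ of $o_n$ a.e. Hence for every $x\in V$ there is a constant $c_x$ such that
$$d(o_n,x_no_n)\le c_x(\lambda_n+1)\quad\text{a.e.}$$
If $\lambda_n$ is $\omega$-bounded, we are done. Suppose it is not.

*The limit tree.* The group $V$ acts on the $\mathbb R$-tree $Y'=\lim_\omega(X_n,d/\lambda_n,o_n)$. By the choice of $o_n$, the group $\langle S\rangle$ has no fixed point, so it contains a hyperbolic element. Let $Y$ be the minimal $V$-invariant subtree.

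Every $A\in\mathcal D$ is elliptic in $Y$. This is clear if $A$ is finite. If $A$ is infinite, (E) shows that $(p_n)$ defines a point $p\in Y'$, which $A$ fixes. It also shows that any $N+1$ elements of $A$ have $p$ as their only common fixed point. A finitely generated group that is elliptic in $Y'$ is elliptic in $Y$, so $p\in Y$.

*Arc stabilisers.* We need four properties. The first two are the usual consequences of acylindricity; compare [RS] and [GH, §4].

(i) *A subgroup that fixes an arc, or acts on a line by translations, has at most $N$ distinct commutators.* Approximate the arc, or a sufficiently long segment of the line, by geodesics in $X_n$. On the middle part of these geodesics, each of finitely many given elements acts a.e. as a shift, up to an error of at most $20\delta$. Their commutators therefore move a segment of length $>R$ by less than $1000\delta$.

Such a subgroup has finite conjugacy classes. So each of its finitely generated subgroups has a centre of finite index, and it is locally virtually abelian.

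(ii) *Tripod stabilisers are finite.* An element fixing a tripod moves the centre of an approximating triangle, and a long initial segment of a leg, by less than $1000\delta$ a.e. There are at most $N$ such elements.

(iii) *A finite subgroup $F$ fixing an arc has order $\le C$.* Its coordinates form a finite subgroup of $\Gamma_n$ a.e. Take quasi-centres of the orbits of points approximating the two ends of the arc. These give two $F$-bounded sequences representing distinct points of $Y'$. Now apply assumption 2.

(iv) *An arc $I$ with infinite stabiliser is stable.* Let $x$ fix a subarc of $I$. By (i), applied to the subarc, the centraliser $Z$ of $x$ in the stabiliser of $I$ is infinite. By (ii), the fixed subtree of $Z$ contains no tripod, so it is an interval. It contains $I$. The element $x$ preserves this interval and fixes a subarc, so it fixes $I$.

*The contradiction.* By (ii)–(iv), stabilisers of tripods and of unstable arcs have order $\le C$. By Theorem 2.2 and (V2), $Y$ is a graph of actions. Cut its simplicial pieces into edges. Then $Y$ has a transverse covering by arcs, lines, and Seifert type pieces with finite kernel.

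Consider the skeleton of this covering: the incidence tree of the pieces and the points lying in at least two pieces. It is minimal, and all point stabilisers of $Y$ are elliptic in it [Gu, §1]. An edge stabiliser of the skeleton preserves a piece and fixes a point of it. For an arc or a line, it has a subgroup of index $\le2$ fixing an arc. For a Seifert type piece, it maps with finite kernel to a finite or boundary subgroup of the orbifold group. In all cases it belongs to $\mathcal E$, by (i) and Lemma 3.1(a).

By (V1), the skeleton is a point, so $Y$ is a single piece. It is not an arc, because the action is nontrivial. It is not a line, by (i) and $V\notin\mathcal E$. So it is of Seifert type. An essential simple closed curve on the orbifold now gives a nontrivial splitting of $V$ over a virtually cyclic group, in which all point stabilisers of $Y$ are elliptic. This contradicts (V1). ∎

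### 5.4. Periodicity

**Proposition 5.4.** *Every rigid vertex group $V$ is locally periodic.*

*Proof.* **Step 1: one ultrafilter.** Apply Lemma 5.3 with $\Gamma_n=G$ and $X_n=X$. Assumption 1 holds because members of $\mathcal D$ fix cone vertices. Assumption 2 follows from Lemma 5.2(a),(c). So, for every $\omega$, the group $V$ preserves a component $T_\omega$ of $\mathcal F_\omega$.

This tree is $(2,C)$-acylindrical by Lemma 5.2(b). The $D_i$, and the members of $\mathcal H_\omega$ contained in $V$, are elliptic in it: this is clear for finite groups, and follows from Lemma 5.2(d) otherwise. Every locally periodic subgroup of $V$ is elliptic in it, by Lemma 5.2(e) and (T).

Suppose $A\le V$ is locally periodic and $A\notin\mathcal E$. Choose $\omega$ with $A\notin\mathcal E_\omega$. Then $A$ fixes exactly one vertex of $T_\omega$, and that vertex is plain. Its stabiliser $W(A)$ in $V$ is therefore the largest locally periodic subgroup of $V$ containing $A$. It is self-normalising in $V$.

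**Step 2: finitely many ultrafilters.** For each finite nonempty set $J$ of ultrafilters, we construct a $V$-tree $T_J$ such that:

- edge stabilisers are locally periodic and belong to $\mathcal E_J$;
- each vertex stabiliser is locally periodic or belongs to $\mathcal E_J$;
- the $D_i$, and the members of $\mathcal H_J$ contained in $V$, are elliptic.

Step 1 handles $|J|=1$. Suppose $T_J$ is given, and let $J'=J\cup\{\omega\}$. Replace each vertex $v$ of $T_J$ by a copy $\{v\}\times T_\omega$, with the diagonal action. For each edge $e=vw$, choose equivariantly a vertex $p_e\in T_\omega$ fixed by the locally periodic group $V_e$. Join $(v,p_e)$ to $(w,p_e)$.

The resulting tree has locally periodic edge stabilisers, and satisfies the second and third conditions for $J'$. Obtain $T_{J'}$ by collapsing all edges whose stabilisers are not in $\mathcal E_{J'}$.

It remains to check the stabiliser of a nontrivial collapsed subtree. All edge and vertex stabilisers in that subtree lie outside $\mathcal E_{J'}$. So they are locally periodic and lie outside $\mathcal E$. By connectedness, they all have the same value $W$ of $W(\cdot)$. The stabiliser of the subtree normalises $W$, so it lies in $W$ and is locally periodic.

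**Step 3: passage to the limit.** Suppose $V$ is not locally periodic. Choose a finite non-periodic set $S\subset V$ with $\langle S\rangle\notin\mathcal E$. Since $L$ has only countably many finite subsets, there are finite sets $J_1\subset J_2\subset\cdots$ of ultrafilters with
$$\langle S\rangle\notin\mathcal E_{J_1},\qquad\bigcap_n\mathcal E_{J_n}=\mathcal E.$$

The group $\langle S\rangle$ is not elliptic in $T_{J_n}$. By (V2), edge stabilisers of the minimal $V$-subtree of $T_{J_n}$ have order $>2C$. Applying Lemma 4.1 to this subtree gives a $(2,C)$-acylindrical $V$-tree $Z_n$ with edge stabilisers in $\mathcal E_{J_n}$. Members of $\mathcal D$ are elliptic in $Z_n$, and $\langle S\rangle$ is not.

Apply Lemma 5.3 with $\Gamma_n=V$, $X_n=Z_n$, the diagonal embedding, and any ultrafilter. Assumption 2 holds because a finite group of order $>C$ has a nonempty fixed set of diameter $\le2$ in $Z_n$. We obtain a $V$-bounded sequence $(o_n)$.

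The unscaled ultralimit $Z$ of $(Z_n,o_n)$ is a $(2,C)$-acylindrical simplicial $V$-tree. Its edge stabilisers belong to $\bigcap_n\mathcal E_{J_n}=\mathcal E$. An element $x$ that is elliptic in every $Z_n$ fixes the midpoints of the segments $[o_n,xo_n]$, so it is elliptic in $Z$. By (T), members of $\mathcal D$ are elliptic in $Z$.

By (V1), $V$ fixes a vertex of $Z$. The finite set $S$ then fixes a vertex of $Z_n$ for a.e. $n$. This is a contradiction. ∎

## 6. Lifting, and the proof of Theorem A

We assume the following, and will prove that $\varphi$ is injective.

**(†)** If $\psi=\operatorname{ad}_g\circ\varphi^k$ with $g\in G$ and $k\ge1$, and $Q\le G$ is finitely generated and elementary with $\psi(Q)=Q$, then $\psi|_Q$ is injective.

### 6.1. Lifts

A *lift* of a subgroup $A\le L$ is a sequence of homomorphisms $s_n:A\to G$, defined for all large $n$, such that
$$\eta s_n=\nu^n|_A,\qquad s_{n+1}=\varphi s_n.$$
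We identify lifts that agree for all large $n$.

For each $x\in A$ we have $s_n(x)=x_n$ for all large $n$, with a threshold depending on $x$. So a finitely generated subgroup has at most one lift, and a finitely presented subgroup has exactly one. A *section* over $A$, meaning a homomorphism $\sigma:A\to G$ with $\eta\sigma=\mathrm{id}_A$, gives the lift $s_n=\varphi^n\sigma$.

The group $\Lambda$ acts on lifts, taking a lift of $A$ to a lift of the corresponding conjugate of $A$:
$$(g\cdot s)_n(x)=g_ns_n(g^{-1}xg)g_n^{-1}\quad(g\in L),\qquad (t^k\cdot s)_n(x)=s_{n+k}(\nu^{-k}x).$$
Every element of $A$ fixes every lift of $A$.

For a positive element $\beta=gt^k$, put $\psi_n=\operatorname{ad}_{g_n}\circ\varphi^k$. Then
$$\eta\psi_0=\beta\eta,\qquad\varphi\psi_n=\psi_{n+1}\varphi,\qquad\ker\psi_n^r=\ker\varphi^{kr}.$$
If $\beta$ normalises $A$, a lift $s$ of $A$ is $\beta$-invariant exactly when
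$$s_n\circ\beta=\psi_n\circ s_n\tag{1}$$
for all large $n$.

**Lemma 6.1.** *Let $A\le L$ be finitely generated and normalised by a positive element $\beta$. If $A\in\mathcal E$, or if $\beta$ centralises $A$, then $A$ has a lift.*

*Proof.* Let $\psi=\psi_0$, and choose a finitely generated $\widetilde A\le G$ with $\eta(\widetilde A)=A$. The finitely generated groups $\widetilde A$ and $\psi(\widetilde A)$ have the same image in $L$. So for large $r$, the group $Q=\psi^r(\widetilde A)$ satisfies $\psi(Q)=Q$ and $\eta(Q)=A$.

If $A\in\mathcal E$, then $Q$ is elementary for large $r$, and $\psi|_Q$ is injective by (†). If $\beta$ centralises $A$, then $\psi|_Q$ is the identity for large $r$. In both cases $Q\cap K=1$, so $(\eta|_Q)^{-1}$ is a section over $A$. ∎

**Lemma 6.2.** *Let $\beta$ be positive. Let $A\le L$ be an increasing union of finitely generated subgroups $A_j$, each normalised by $\beta$. Then $A$ has at most one $\beta$-invariant lift. It has one if every $A_j$ has a lift.*

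*Proof.* For uniqueness, let $s$ and $s'$ be $\beta$-invariant, and fix $n$ for which both satisfy (1). The maps $s_n$ and $s'_n$ agree modulo $K$. Since $A_j$ is finitely generated, $\psi_n^rs_n=\psi_n^rs'_n$ on $A_j$ for some $r$. By (1), $s_n\beta^r=s'_n\beta^r$ on $A_j$. As $\beta(A_j)=A_j$, we get $s_n=s'_n$ on $A_j$. The index $n$ does not depend on $j$, so $s=s'$.

For existence, write $\beta=gt^k$ and $\psi=\psi_0$. Let $s$ be a lift of $A_j$. Take $q$ large and write $\beta^q=ht^{kq}$ with $h\in L$. Then
$$\tau=\operatorname{ad}_{h_0}\circ s_{kq}\circ\beta^{-q}$$
is a section over $A_j$. So is $\psi\tau\beta^{-1}$. These two sections agree after composition with some power $\psi^r$. It follows that $\sigma_j=\psi^r\tau\beta^{-r}$ is a section satisfying $\sigma_j\beta=\psi\sigma_j$.

The uniqueness argument, with $n=0$, shows that $\sigma_{j+1}$ extends $\sigma_j$. The union $\sigma$ of these maps is a section over $A$, and $s_n=\varphi^n\sigma$ satisfies (1). ∎

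**Lemma 6.3.** *Let $B\le L$ act on a tree with finite quotient. Suppose there is a $B$-equivariant family of lifts $s^v$ of the vertex stabilisers, such that the lifts at the two ends of each edge restrict to the same lift of its stabiliser. Then $B$ has a lift.*

*Proof.* Use the Bass–Serre presentation of $B$, with finitely many vertex groups and stable letters. Define $s_n$ to be $s_n^v$ on each of these vertex groups, and send each stable letter $u$ to $u_n$. The relations associated with one edge of the quotient graph assert the equality of two lifts of the edge group. They therefore all hold for large $n$. There are finitely many edges, so $s_n$ is a homomorphism for large $n$. The two identities defining a lift hold on generators. ∎

An equivariant family is obtained by choosing a lift at one vertex of each orbit and translating. This is well defined because $B_v$ fixes every lift of $B_v$.

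### 6.2. Lifting the canonical splitting

**Proposition 6.4.** *Every infinite vertex stabiliser $U$ of the Linnell tree has a lift.*

*Proof.* We apply Lemma 6.3 to $T_U$. At a surface vertex, take the unique lift of its finitely presented stabiliser.

**Rigid vertices.** Let $v$ be rigid, with stabiliser $V$ and representative incident edges $e_1,\dots,e_m$. Choose a finite set $S\subset V$ with $\langle S\rangle\notin\mathcal E$, containing $C+1$ elements of each $D_i=U_{e_i}$. By Proposition 5.4, a positive element $\beta$ centralises $S$.

The infinite group $\langle S\rangle$ lies in both $U$ and $\beta(U)$, so $\beta\in\Lambda_U$. The vertex $v$ is the only vertex of $T_U$ fixed by $S$. The other end of $e_i$ is the only elementary vertex fixed by $S\cap D_i$. Hence $\beta$ fixes $v$ and every $e_i$.

Let $x\in V$. Some positive $\beta'$ centralises $S\cup\{x\}$. By Lemma 3.1(c), the centraliser of $S$ in $\Lambda$ meets $L$ in a finite group, so it is virtually cyclic. Thus $\beta$ and $\beta'$ have a common positive power, and a power of $\beta$ centralises $x$.

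Consequently $V$ is an increasing union of finitely generated subgroups, each normalised by $\beta$ and centralised by a power of $\beta$. Lemmas 6.1 and 6.2 give a $\beta$-invariant lift $s^v$ of $V$. Extend these choices $U$-equivariantly. By conjugating $\beta$, we obtain:

**(P)** For each edge $e$ at a rigid vertex $v$, there is a positive $\beta_e\in\Lambda_U$ that fixes $e$ and $s^v$, and acts on $U_e$ with finite orbits.

**Elementary vertices.** Let $w$ be elementary, with stabiliser $M$. Edge stabilisers at surface vertices are finitely generated. So $M$ is generated by a finite set $F_0$ and the stabilisers $B_1,\dots,B_r$ of finitely many edges joining $w$ to rigid vertices. Let $\beta_1,\dots,\beta_r$ be given by (P) for these edges, and let $\beta\in\Lambda_U$ be any positive element fixing $w$.

After passing to powers, these elements all have the same exponent of $t$. The stabiliser of $w$ in $\Lambda_U$ meets $L$ in $M$. Hence $\beta_i=m_i\beta$ with $m_i\in M$. Add the $m_i$ to $F_0$.

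Choose finite $\beta_i$-invariant sets $F_i\subset B_i$, large enough that
$$A=\langle F_0,F_1,\dots,F_r\rangle$$
contains $\beta^{\pm1}(F_0)$. For $i\ge1$, the equality $F_i=m_i\beta(F_i)m_i^{-1}$ gives
$$\beta(F_i)=m_i^{-1}F_im_i\subset A,\qquad \beta^{-1}(F_i)=\beta^{-1}(m_i)\,F_i\,\beta^{-1}(m_i)^{-1}\subset A.$$
Thus $\beta(A)=A$. Letting the $F_i$ grow, we express $M$ as an increasing union of finitely generated members of $\mathcal E$ normalised by $\beta$. Lemmas 6.1 and 6.2 give a $\beta$-invariant lift $s^w$ of $M$. Extend these choices $U$-equivariantly.

The lift $s^w$ is fixed by $\langle M,\beta\rangle$, which has finite index in the stabiliser of $w$ in $\Lambda_U$. So every element of that stabiliser has a positive power fixing $s^w$.

**Agreement on edges.** Let $e$ join $v$ to an elementary vertex $w$. If $v$ is of surface type, then $U_e$ is finitely generated, so $s^v$ and $s^w$ agree on it.

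If $v$ is rigid, some positive power of $\beta_e$ fixes both $s^v$ and $s^w$. By (P), $U_e$ is an increasing union of finitely generated subgroups normalised by this power. The uniqueness statement of Lemma 6.2 shows that $s^v$ and $s^w$ agree on $U_e$.

Lemma 6.3 now gives a lift of $U$. ∎

### 6.3. Proof of Theorem A

Assume (†). Every vertex stabiliser of the Linnell tree has a lift, either because it is finite or by Proposition 6.4. These lifts agree on the finite edge stabilisers. By Lemma 6.3, $L$ has a lift $s$.

For large $n$, the homomorphisms $s_n\eta$ and $\varphi^n$ agree on a finite generating set of $G$, so they are equal. Hence $K=\ker\varphi^n$, and in particular $\ker\varphi^{n+1}=\ker\varphi^n$. Since $\varphi^n$ is surjective, $\varphi$ is injective.

So if $\varphi$ is not injective, then (†) fails. There are then $\psi=\operatorname{ad}_g\circ\varphi^k$ and a finitely generated elementary subgroup $Q$ such that $\psi(Q)=Q$ and $\psi|_Q$ is not injective.

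Virtually cyclic groups are Hopfian. Therefore $Q\le hPh^{-1}$ for some $h\in G$ and some member $P$ of the original collection $\mathcal P$. Replace $Q$ by $h^{-1}Qh$, and $\psi$ by
$$\operatorname{ad}_{h^{-1}}\circ\psi\circ\operatorname{ad}_h=\operatorname{ad}_{h^{-1}\psi(h)g}\circ\varphi^k.$$
This gives the conclusion of Theorem A. ∎
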